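# The supersingular locus and local–global compatibility for Hilbert modular forms

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $F$ be a totally real field. We prove that the $p$-adic Galois representation of a cuspidal Hilbert eigenform over $F$ of paritious weight is compatible with the local Langlands correspondence, monodromy operator included, at every place not dividing $p$. The new case is that of a special place in partial weight one. There is no hypothesis on $p$, on the level at $p$, or on the residual representation.

**Contents**

1. Introduction
2. On the supersingular locus of Hilbert modular varieties
3. The monodromy at a special place

## 1 Introduction

Let $F$ be a totally real field of degree $d$, with absolute Galois group $G_F$. Fix a prime $p$ and an isomorphism $\overline{\mathbb Q}_p\simeq\mathbb C$. A *Hilbert representation of weight* $(k_\tau)$ is a cuspidal automorphic representation $\pi$ of $\mathrm{GL}_2$ over $F$ whose component at each real place $\tau$ is a discrete series of weight $k_\tau\ge2$, or a limit of discrete series ($k_\tau=1$). We require its central character at $\tau$ to be $t\mapsto t^{k_0}$, where $k_0\equiv k_\tau \pmod 2$ is independent of $\tau$.

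An irreducible representation $\rho_\pi:G_F\to \mathrm{GL}_2(\overline{\mathbb Q}_p)$ is attached to $\pi$. It is due to Carayol [Car86b], Taylor [Tay89] and Blasius–Rogawski [BR93] when all $k_\tau\geq2$, to Rogawski–Tunnell [RT83] when all $k_\tau=1$, and to Jarvis [Jar97] in *partial weight one*. Local–global compatibility at a finite place $v\nmid p$ is the assertion
$$\mathrm{WD}(\rho_\pi|_{G_{F_v}})^{F\text{-ss}}\simeq \mathrm{rec}(\pi_v\otimes|\det|^{-1/2}),\tag{1}$$
where uniformizers correspond to geometric Frobenius elements. These works prove (1) if all $k_\tau\ge 2$ or if $\pi_v$ is not special, and they always prove it after semisimplification. See [New15, Thm. 1.1, Rem. 1.2, 1.3] for these statements and for irreducibility.

It remains to show that the monodromy operator is nonzero when $\pi$ has partial weight one and $\pi_v$ is special. Such $\pi$ exist, by Moy and Specter [MS15]. The difficulty is that $\rho_\pi$ is constructed as a $p$-adic limit, and a limit of nonzero operators can be zero.

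Newton [New15, Thm. 1.4] proved nonvanishing when $p$ is unramified in $F$, each $\pi_{\mathfrak p}$ with $\mathfrak p\mid p$ is unramified with distinct Satake parameters, and $\overline\rho_\pi$ is irreducible. He points out that special components above $p$ appear to be beyond his method. Luu [Luu15] gave a conditional approach in the ordinary case. We settle the general case.

**Theorem A.** (Theorem 3.2.1) *Compatibility (1) holds for every totally real $F$, every Hilbert representation $\pi$, every prime $p$ and every finite place $v\nmid p$.*

In particular, $\rho_\pi$ and $\pi\otimes|\det|^{-1/2}$ have the same conductor, $L$-factor and $\varepsilon$-factor at every finite place away from $p$.

The proof takes place near the supersingular locus of the Hilbert modular variety. After a quadratic base change, we may assume:

**(H)** $[F_{\mathfrak p}:\mathbb Q_p]$ is even for every $\mathfrak p\mid p$.

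The supersingular locus is then large enough to force algebraicity.

**Theorem B.** (Theorem 2.4.4) *Assume (H). Let $X$ be a connected component of the splitting model of the Hilbert modular variety, and let $u$ be a section of an algebraic vector bundle on the formal completion of $X$ along its supersingular locus. At each point where all partial Hasse invariants vanish, the germ of $u$ is algebraic over the function field of $X$.*

The overall plan is Newton's [New13, New15]: if the monodromy vanished, a $p$-adic form of Mazur's principle [Rib90, Jar99] would remove $v$ from the level. He uses eigenvarieties and analytic continuation, which we replace by Theorem B. Evaluating modular forms at supersingular points to obtain quaternionic forms goes back to Serre [Ser96], and was done $p$-adically by Howe [How22]. Degrees on curves in Goren–Oort strata were used by Diamond and Kassaei [DK17, DK23] to study weights modulo $p$. Deducing algebraicity from a growth estimate is Siegel's classical argument; compare [Har68] for formal schemes.

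In 2.1 and 2.2 we recall the splitting model and show that its one-dimensional strata are supersingular. Paragraph 2.3 establishes a positivity property of these curves, from which 2.4 deduces Theorem B. In 2.5 we pass from Hilbert modular forms to functions on a definite quaternion algebra, and back to formal sections. In 3.1 we lower the level of such functions using the Čerednik–Drinfeld uniformization, with a denominator independent of the level at $p$. Theorem A follows in 3.2.

## 2 On the supersingular locus of Hilbert modular varieties

Throughout this section we assume (H). In particular $d\ge2$. The prime $p$ may equal $2$ and may ramify in $F$.

### 2.1 Recollections on the splitting model

**2.1.1** Let $L$ be a finite extension of $W(\overline{\mathbb F}_p)[1/p]$ containing the conjugates of $F$. Write $\mathcal O$ for its ring of integers, $\varpi$ for a uniformizer and $\mathbb F=\overline{\mathbb F}_p$. We fix an embedding $L\subset\mathbb C$, which identifies $\Sigma=\mathrm{Hom}(F,L)$ with the set of real places. We write $\mathbb A$ for the finite adèles of $F$; superscripts indicate omitted places.

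A compact open subgroup $U\subset\mathrm{GL}_2(\mathbb A^p)$ is called *small* if it is sufficiently small in the sense of [Dia23, §2.2], up to conjugation, and has torsion-free image in $\mathrm{GL}_2(F\otimes\mathbb Q_\ell)$ for some $\ell\ne p$. For such $U$, let $X_U$ be the $\mathcal O$-scheme classifying tuples $(A,\mathcal F,\lambda,\eta)$ up to prime-to-$p$ quasi-isogeny, where:

- $A$ is an abelian scheme of dimension $d$ with an action of $\mathcal O_F$;
- $\mathcal F$ is a Pappas–Rapoport filtration of $\omega_A$, whose graded pieces are line bundles $\omega_i$ ($i\in\Sigma$) on which $\mathcal O_F$ acts through $i$;
- $\lambda$ is an $\mathcal O_F$-linear prime-to-$p$ quasi-polarization;
- $\eta$ is a $U$-orbit of isomorphisms $(\mathbb A^p)^2\simeq V^p(A)$.

By *loc. cit.*, $X_U$ is a disjoint union of smooth quasi-projective $\mathcal O$-schemes of relative dimension $d$. The transition maps are finite étale, $\mathrm{GL}_2(\mathbb A^p)$ acts on the tower, and
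$$X_U(\mathbb C)=\mathrm{SL}_2(\mathcal O_{F,(p)})\backslash\big(\mathfrak H^\Sigma\times \mathrm{GL}_2(\mathbb A^p)/U\big).$$
The connected components are indexed by $(\mathbb A^p)^\times/\det U$. Each has a geometrically connected generic fibre and a nonempty special fibre.

**2.1.2** Let $\mathfrak p\mid p$ have ramification index $e$ and residue degree $f$. The embeddings above $\mathfrak p$ are indexed by pairs $(j,l)$, with $j\in\mathbb Z/f$ and $1\le l\le e$. The lexicographic order arranges them in a cycle of length $ef$. Write $i^-$ for the predecessor of $i=(j,l)$, and put $n_i=p$ if $l=1$ and $n_i=1$ otherwise. The product of the $n_i$ around the cycle is $q_{\mathfrak p}=p^f$.

On the special fibre, Reduzzi and Xiao define partial Hasse invariants $h_i$, which are sections of
$$\mathcal L_i=\omega_{i^-}^{n_i}\otimes\omega_i^{-1}.$$
If $\varpi_{\mathfrak p}$ is a uniformizer of $F_{\mathfrak p}$, then $h_i$ is induced by $\varpi_{\mathfrak p}$ for $l>1$, and by $V\circ\varpi_{\mathfrak p}^{1-e}$ for $l=1$. For $I\subset\Sigma$, let $Z_I$ be the common zero scheme of the $h_i$ with $i\in I$.

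**2.1.3 Fact** ([RX17, Thm. 3.10], [DK23, Lem. 5.1, Cor. 5.7]). *On each connected component of $X_U$:*

1. *$Z_I$ is smooth of pure dimension $d-|I|$, and is proper if $I\neq\emptyset$;*
2. *$\omega_{i^-}^{n_i}\otimes\omega_i$ is trivial on $Z_{\{i\}}$;*
3. *every irreducible component of every $Z_I$ meets the finite set $Z_\Sigma$.*

These properties pass between levels along finite étale maps.

**2.1.4** Let $\delta_i$ be the line bundle obtained from $\wedge^2_{\mathcal O_F\otimes\mathcal O_{X_U}}H^1_{\rm dR}(A)$ by extension of scalars along $i$. Fix $N\geq0$ and integers $k_i,l_i$ with $k_i+2l_i$ independent of $i$. Put
$$\mathcal E=\mathcal O_{A[p^N]}\otimes\bigotimes_{i\in\Sigma}\omega_i^{k_i}\delta_i^{l_i},$$
where the first factor is the direct image of the structure sheaf of $A[p^N]$. This is a vector bundle on $X_U$. It depends only on $(A[p^\infty],\mathcal F)$ with its $\mathcal O_F$-action, functorially for isomorphisms.

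Let $\mathcal M(U)\subset H^0(X_U,\mathcal E)$ consist of the sections invariant under $\lambda\mapsto\nu\lambda$ for all totally positive $\nu\in\mathcal O_{F,(p)}^\times$. Decompose $(\mathcal O_F/p^N)^2$ into orbits under $\mathrm{GL}_2(\mathcal O_F\otimes\mathbb Z_p)$. This identifies $\mathcal M(U)\otimes\mathbb C$ with the direct sum, over $\mathfrak a\mid p^N$, of the spaces of Hilbert modular forms of weight $(k,l)$ and level $U\cdot U_1(\mathfrak a)$. By the theory of newvectors, every Hilbert representation occurs in such a space.

### 2.2 The one-dimensional strata

A *curve of type* $\tau\in\Sigma$ is a connected component of $Z_{\Sigma\smallsetminus\{\tau\}}$. It is smooth and proper, and it meets $Z_\Sigma$.

**2.2.1 Lemma.** *A curve of type $\tau$ is contained in the supersingular locus.*

*Proof.* Take a geometric point of the curve and a prime $\mathfrak p\mid p$. Let $\bigoplus_{j\in\mathbb Z/f}\mathbb D_j$ be the $\mathfrak p$-part of the contravariant Dieudonné module, with Frobenius $\Phi:\mathbb D_j\to\mathbb D_{j+1}$. The filtration $\mathcal F$ gives lattices
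$$p\mathbb D_j=\Lambda_j^0\subset\dots\subset\Lambda_j^e=V\mathbb D_{j+1}=\Phi^{-1}\Lambda_{j+1}^0.$$
Put $\Lambda_{je+l}=\Phi^{-j}\Lambda_j^l$. This defines a chain $(\Lambda_i)_{i\in\mathbb Z}$ of rank-two lattices in $\mathbb D_0[1/p]$. Its successive quotients have length one, and $\Lambda_{i+ef}=\Phi^{-f}\Lambda_i$.

Since $V=p\Phi^{-1}$, both kinds of Hasse invariant are, up to a unit and a Frobenius twist, the map
$$\varpi_{\mathfrak p}:\Lambda_i/\Lambda_{i-1}\to\Lambda_{i-1}/\Lambda_{i-2}.$$
So $h_i$ vanishes exactly when $\varpi_{\mathfrak p}\Lambda_i=\Lambda_{i-2}$. This holds outside at most one class modulo $ef$. As $ef$ is even, it holds for all $i$ of one parity. For such $i$ we obtain $\varpi_{\mathfrak p}^{ef/2}\Phi^{-f}\Lambda_i=\Lambda_i$, so the only slope is $1/2$. ∎

**2.2.2** Choose a supersingular elliptic curve $E$ over $\mathbb F$, and put
$$A_0=E\otimes\mathcal O_F,\qquad D=\mathrm{End}_F^0(A_0)=\mathrm{End}^0(E)\otimes F,\qquad J=(D\otimes\mathbb Q_p)^\times.$$
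The quaternion algebra $D$ is totally definite and, by (H), split at every finite place. A basis of $V^p(A_0)$ identifies $(D\otimes_F\mathbb A)^\times$ with $J\times\mathrm{GL}_2(\mathbb A^p)$.

A *test scheme* is a connected noetherian $\mathcal O$-scheme $T$ on which $p$ is nilpotent. A *framing* of $A/T$ is an $F$-linear quasi-isogeny $\xi:A_0\times T_{\mathbb F}\to A\times_T T_{\mathbb F}$. Two framings differ by an element of $D^\times$. Recall that quasi-isogenies of abelian schemes, and of $p$-divisible groups, lift uniquely along nilpotent thickenings of test schemes.

**2.2.3 Lemma.** *The universal abelian scheme admits a framing on every curve $C$ of type $\tau$, hence on every infinitesimal neighbourhood of $C$ in $X_U$.*

*Proof.* Over an algebraic closure of $\mathbb F(C)$, there is a quasi-isogeny $A_0\to A$, by Lemma 2.2.1 and [Oor74, Thm. 4.2]. By Skolem–Noether we may take it $F$-linear. It is defined over a finite separable extension of $\mathbb F(C)$.

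The Galois group of $\mathbb F(C)$ therefore acts on $V_\ell(A)$ through a finite group. Since $U$ is small, this action is trivial for a suitable $\ell$. So the quasi-isogeny is Galois invariant and is defined over $\mathbb F(C)$. It extends over $C$ by the Néron property. ∎

### 2.3 A computation of degrees

**2.3.1** Let $C$ be a curve of type $\tau$, with $\tau$ above $\mathfrak p$. Put $s(C)=|C\cap Z_\Sigma|\geq1$ and $a_i^\tau=\deg(\omega_i|_C)/s(C)$. The section $h_\tau|_C$ has simple zeros exactly at $C\cap Z_\Sigma$. Thus Fact 2.1.3 gives
$$n_ia^\tau_{i^-}+a^\tau_i=0\quad(i\ne\tau),\qquad n_\tau a^\tau_{\tau^-}-a^\tau_\tau=1.$$
Going around the cycles, we find that $a_i^\tau=0$ if $i$ is not above $\mathfrak p$, and that $n_\tau a^\tau_{\tau^-}=-q_{\mathfrak p}a^\tau_\tau$. Hence $a^\tau_\tau=-1/(q_{\mathfrak p}+1)$. All the $a_i^\tau$ therefore depend only on $\tau$, and
$$n_\tau a^\tau_{\tau^-}+a^\tau_\tau=\frac{q_{\mathfrak p}-1}{q_{\mathfrak p}+1}>0.$$
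Define
$$b_{\tau i}=n_ia^\tau_{i^-}-a_i^\tau=\frac{\deg(\mathcal L_i|_C)}{s(C)},\qquad \ell_\tau(m)=\sum_i b_{\tau i}m_i\quad(m\in\mathbb R^\Sigma).$$
Note that $b_{\tau\tau}=1$. We regard $\mathbb R^I$ as a coordinate subspace of $\mathbb R^\Sigma$, and write $|m|=\sum m_i$.

**2.3.2 Lemma.** *For every nonempty $I\subset\Sigma$ there is $c^I\in\mathbb R^I_{>0}$ such that $\ell_\tau(c^I)>0$ for all $\tau\in I$.*

*Proof.* Suppose not. Then the image of $\mathbb R^I_{>0}$ under $(\ell_\tau)_{\tau\in I}$ is a convex cone disjoint from $\mathbb R_{>0}^I$. A separating hyperplane gives a nonzero $\mu\in\mathbb R^I_{\ge0}$ with $\sum_\tau\mu_\tau b_{\tau i}\le0$ for all $i\in I$.

Put $\alpha_i=\sum_\tau\mu_\tau a_i^\tau$. By 2.3.1, $n_i\alpha_{i^-}+\alpha_i$ is a positive multiple of $\mu_i$; in particular it vanishes for $i\notin I$. For $i\in I$ we have $n_i\alpha_{i^-}-\alpha_i\le0$. Multiplying gives $n_i^2\alpha_{i^-}^2\le\alpha_i^2$ for every $i\in\Sigma$. Around a cycle this yields $q_{\mathfrak p}^2\alpha_i^2\le\alpha_i^2$. So $\alpha=0$, and then $\mu=0$, a contradiction. ∎

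**2.3.3 Lemma.** *There is $\epsilon>0$ with the following property. For every nonempty $\Delta\subset\mathbb N^\Sigma$, there is an ordering $i_1,\dots,i_d$ of $\Sigma$ such that the lexicographically least element $m$ of $\Delta$ satisfies $\ell_{i_d}(m)\ge\epsilon|m|$.*

*Proof.* Normalize $|c^I|=1$, and let $\epsilon$ be the least of the numbers $\ell_\tau(c^I)$ with $\tau\in I\subset\Sigma$.

Start with $I_0=\Sigma$, $m^0=0$ and $\Delta_0=\Delta$. Suppose that $r<d$ and $\emptyset\ne\Delta_r\subset m^r+\mathbb R_{\ge0}^{I_r}$. Put
$$t_r=\min\{(z_i-m^r_i)/c_i^{I_r}\ :\ z\in\Delta_r,\ i\in I_r\}\ \geq 0.$$
The minimum is attained because the $z_i$ are natural numbers. Let $i_{r+1}$ be an index at which it is attained. Put $m^{r+1}=m^r+t_rc^{I_r}$ and $I_{r+1}=I_r\smallsetminus\{i_{r+1}\}$. Let $\Delta_{r+1}$ be the subset of $\Delta_r$ on which the coordinate $i_{r+1}$ is least. Then $\emptyset\neq\Delta_{r+1}\subset m^{r+1}+\mathbb R_{\ge0}^{I_{r+1}}$.

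At the end, $\Delta_d$ consists of the lexicographic minimum $m=\sum_{r<d}t_rc^{I_r}$. Since $i_d\in I_r$ for every $r<d$, we get $\ell_{i_d}(m)\ge\epsilon\sum t_r=\epsilon|m|$. ∎

### 2.4 The algebraicity of formal sections

**2.4.1** Fix a connected component $X$ of $X_U$, and let $\mathcal S=X\cap Z_\Sigma$, a nonempty finite set. For a vector bundle $\mathcal V$ on $X$, define
$$\widehat\Gamma(X,\mathcal V)\subset\prod_{x\in\mathcal S}\mathcal V\otimes\widehat{\mathcal O}_{X,x}$$
as follows. A family $(u_x)$ belongs to it if, for every curve $C\subset X$ of any type, there is a section $u_C$ of $\mathcal V$ on the formal completion $X_{/C}$ with germ $u_x$ at each $x\in C\cap\mathcal S$. These $\mathcal O$-modules are compatible with tensor products and with maps of bundles. By Lemma 2.2.1, a formal section along the supersingular locus gives such a family.

**2.4.2 Lemma.** *Let $C$ be a smooth connected closed curve in a smooth $\mathbb F$-variety $Z$, let $x\in C$ be a closed point, and let $u$ be a section of a vector bundle on $Z_{/C}$.*

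1. *If the germ of $u$ at $x$ is zero, then $u=0$.*
2. *Let $h$ be a section of a line bundle defining a smooth divisor that contains $C$. If the germ of $u$ at $x$ is divisible by $h$, then so is $u$.*

*Proof.* Let $\mathcal I$ be the ideal of $C$. The sheaves $\mathcal I^n/\mathcal I^{n+1}$ are locally free on the integral curve $C$. So the leading term of a nonzero $u$ has a nonzero germ at $x$, which proves 1. For 2, apply 1 to the restriction of $u$ to the divisor. ∎

**2.4.3 Proposition.** *For every line bundle $\mathcal N$ on $X$, the rank of $\widehat\Gamma(X,\mathcal N^n)$ over $\mathcal O$ is $O(n^d)$ as $n\to\infty$.*

*Proof.* At each $x\in\mathcal S$, trivialize $\mathcal N$ and the $\mathcal L_i$. The completed local ring of the special fibre is then $\mathbb F[[h_i:i\in\Sigma]]$.

Let $u\in\widehat\Gamma(X,\mathcal N^n)$, and suppose that the reductions $\bar u_x$ modulo $\varpi$ are not all zero. Let $\Delta\subset\mathbb N^\Sigma$ be the set of exponents occurring in at least one $\bar u_x$. Take the ordering and the exponent $m$ given by Lemma 2.3.3, and put $\tau=i_d$. Choose $x_0$ such that $m$ occurs in $\bar u_{x_0}$, and let $C$ be the curve of type $\tau$ through $x_0$.

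By Lemma 2.4.2 we may divide $\bar u_C$ by $h_{i_1}^{m_{i_1}}$. Restrict the quotient to $Z_{\{i_1\}}$. Its germs record the terms of the $\bar u_x$ whose $i_1$-exponent is $m_{i_1}$. By minimality of $m$, we may now divide by $h_{i_2}^{m_{i_2}}$ and restrict to $Z_{\{i_1,i_2\}}$. After $d-1$ such steps we have a section on $C$ of
$$\mathcal N^n\otimes\bigotimes_{i\ne\tau}\mathcal L_i^{-m_i}.$$
Its germ at $x_0$ is nonzero, and it vanishes to order at least $m_\tau$ at every point of $C\cap\mathcal S$. Taking degrees gives
$$n\deg(\mathcal N|_C)\ \ge\ s(C)\,\ell_\tau(m)\ \ge\ \epsilon|m|.$$
There are finitely many curves $C$. So there is $\beta>0$, independent of $n$ and $u$, such that some $\bar u_x$ has a nonzero term of degree at most $\beta n$.

Put $P=\prod_x\mathcal N^n\otimes\widehat{\mathcal O}_{X,x}$. The submodule $\widehat\Gamma(X,\mathcal N^n)$ is saturated in $P$. Indeed, if all $u_x$ are divisible by $\varpi$, then so is each $u_C$, by Lemma 2.4.2 and flatness of $X$.

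Take $r$ linearly independent elements of $\widehat\Gamma(X,\mathcal N^n)$, and let $W$ be the saturation of their span. Since $\mathcal O$ is complete and $P$ is torsion-free and $\varpi$-adically separated, $W$ is free of rank $r$. By the preceding bound, $W/\varpi W$ injects into the space of truncations in degree at most $\beta n$. Hence $r\le|\mathcal S|(\beta n+1)^d$. ∎

Let $\mathcal K(X)$ be the function field of $X$. It has transcendence degree $d$ over $L$, and embeds diagonally in
$$\mathcal R(X)=\prod_{x\in\mathcal S}\mathrm{Frac}\,\widehat{\mathcal O}_{X,x}.$$

**2.4.4 Theorem.** *Let $u\in\widehat\Gamma(X,\mathcal V)$. The coordinates of $u$ in any basis of the generic stalk of $\mathcal V$ generate a finite-dimensional $\mathcal K(X)$-subalgebra of $\mathcal R(X)$.*

*Proof.* Choose a very ample $\mathcal N$ such that $\mathcal V^\vee\otimes\mathcal N$ is globally generated. Choose sections $t_0,\dots,t_d$ of $\mathcal N$ such that $t_1/t_0,\dots,t_d/t_0$ are algebraically independent over $L$.

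Let $\theta:\mathcal V\to\mathcal N$ be a map of bundles. The $\binom{n+d+1}{d+1}$ monomials of degree $n$ in $t_0,\dots,t_d,\theta(u)$ lie in $\widehat\Gamma(X,\mathcal N^n)$. By Proposition 2.4.3 they are linearly dependent for large $n$. So $\theta(u)/t_0$ is a root of a nonzero polynomial over $\mathcal K(X)$. The maps $\theta/t_0$ span the dual of the generic stalk, so every coordinate of $u$ is integral over $\mathcal K(X)$. ∎

**2.4.5 Remark.** Let $X'\to X$ be a transition map between connected components. It is finite étale, and $\mathcal S'$ is the inverse image of $\mathcal S$. Therefore $\mathcal R(X')=\mathcal R(X)\otimes_{\mathcal K(X)}\mathcal K(X')$.

### 2.5 The link with the definite quaternion algebra

**2.5.1** For an $\mathcal O$-module $M$, let $\mathcal A(U,M)$ be the module of functions
$$D^\times\backslash\big(J\times\mathrm{GL}_2(\mathbb A^p)\big)/U\longrightarrow M$$
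that are right invariant under some open subgroup of $J$. Right translation gives commuting actions of $J$ and of the Hecke operators away from $p$.

A *framed object* over a test scheme $T$ is a triple $y=(A,\mathcal F,\xi)$, where $(A,\mathcal F)$ is as in 2.1.1 and admits a quasi-polarization $\lambda$ as there, and $\xi$ is a framing. We put $M_y=H^0(T,\mathcal E)$, and $\delta y=(A,\mathcal F,\xi\delta^{-1})$ for $\delta\in D^\times$. The level structures on $A$ are the $\xi\gamma$ with $\gamma\in\mathrm{GL}_2(\mathbb A^p)/U$.

The only positive $F$-linear involution of $D$ is the canonical one. So this is the Rosati involution of $\lambda$, and $\lambda$ is unique up to a totally positive element of $\mathcal O_{F,(p)}^\times$.

**2.5.2 Definition.** A *rule of level* $U$ assigns to each framed object $y$ an element $g_y\in\mathcal A(U,M_y)$, compatibly with isomorphisms and base change, such that
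$$g_{\delta y}(j,\gamma)=g_y(j\delta,\gamma)\qquad(\delta\in D^\times).$$

**2.5.3 Lemma.** *Each $f\in\mathcal M(U)$ determines a rule of level $U$ satisfying*
$$f_y(1,\gamma)=f(A,\mathcal F,\lambda,\xi\gamma).$$
*The construction is linear, and it commutes with Hecke operators and traces away from $p$.*

*Proof.* For $j\in J$, lift $\xi j\xi^{-1}$ to a self-quasi-isogeny $\alpha_j$ of $A[p^\infty]$. Divide $A$ by the kernel of $p^n\alpha_j^{-1}$, for large $n$. This gives an abelian scheme $A_j$ with $\mathcal O_F$-action, a $p$-power quasi-isogeny $\psi_j:A\to A_j$, and an isomorphism $\theta_j:A_j[p^\infty]\to A[p^\infty]$ with $\theta_j\psi_j=\alpha_j^{-1}$. Transport $\mathcal F$ to $A_j$ by $\theta_j$, and put $\xi_j=\psi_j\xi$. On $p$-divisible groups we have
$$\theta_j\xi_j=\xi j^{-1},\qquad(\psi_j^{-1})^*\lambda=\mathrm{Nrd}(j)\,\theta_j^*\lambda.$$
Choose a totally positive $b\in F^\times$ such that $b\,\mathrm{Nrd}(j)$ is a unit at $p$. Then $\lambda_j=b(\psi_j^{-1})^*\lambda$ is a prime-to-$p$ quasi-polarization. Define
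$$f_y(j,\gamma)=f(A_j,\mathcal F,\lambda_j,\xi_j\gamma),$$
viewed in $M_y$ by means of $\theta_j$. This does not depend on $b$ or $\lambda$, by the definition of $\mathcal M(U)$.

For $\delta\in D^\times$, the quasi-isogeny $\xi_{\delta j}\delta\xi_j^{-1}:A_j\to A_{\delta j}$ induces $\theta_{\delta j}^{-1}\theta_j$ on $p$-divisible groups. It is therefore prime to $p$, and it carries $\xi_j\gamma$ to $\xi_{\delta j}\delta\gamma$. Hence $f_y(\delta j,\delta\gamma)=f_y(j,\gamma)$.

Choose $n\ge N$ with $p^n\mathcal O_T=0$. Some $\mathbb Z_p$-lattice in $D\otimes\mathbb Q_p$ acts on $A[p^\infty]$ by endomorphisms. So for $\kappa$ in a small open subgroup of $J$, the map $\alpha_\kappa$ is an automorphism congruent to $1$ modulo $p^n$. It acts trivially on $A[p^N]$ and on $H^1_{\rm dR}(A)$. Replacing $j$ by $j\kappa$ changes only $\theta_j$, which becomes $\alpha_\kappa^{-1}\theta_j$, and so does not change the value. Thus $f_y\in\mathcal A(U,M_y)$.

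Finally, the construction gives
$$f_{\delta y}(j,\gamma)=f_y(\delta^{-1}j\delta,\delta^{-1}\gamma)=f_y(j\delta,\gamma).$$
It commutes with isomorphisms and base change. Hecke operators and traces act on both sides by the same sums of right translates of $\gamma$. ∎

**2.5.4 Lemma.** *A rule $g$ of level $U$ determines an element $\widehat g\in\widehat\Gamma(X,\mathcal E)$ for each component $X$ of $X_U$. This construction is linear and commutes with pullback to a smaller level. For the rule attached to $f\in\mathcal M(U)$, it gives the germs of $f$.*

*Proof.* Let $(A,\mathcal F,\lambda,\eta)$ be a point of $X$ with values in a test scheme, and suppose it admits a framing $\xi$. Write $y=(A,\mathcal F,\xi)$ and $\eta=\xi\gamma$, and assign to the point the value $g_y(1,\gamma)$. This is independent of the framing, because
$$g_{\delta y}(1,\delta\gamma)=g_y(\delta,\delta\gamma)=g_y(1,\gamma).$$
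It is also compatible with base change.

By Lemma 2.2.3, it applies to the infinitesimal neighbourhoods of each curve $C$ and of each $x\in\mathcal S$. This gives the sections $u_C$ and the germs $u_x$ required in 2.4.1. The remaining assertions follow from the formula. ∎

## 3 The monodromy at a special place

We first lower the level on $D^\times$, functorially in the coefficients. The results of §2 then carry this operation over to Hilbert modular forms.

### 3.1 Level lowering with a uniform denominator

**3.1.1** We still assume (H). Fix a finite place $v\nmid p$. Let $K_0,K_1\subset\mathrm{GL}_2(F_v)$ be the maximal compact subgroups attached to two adjacent vertices of the Bruhat–Tits tree $\mathcal T$. For a compact open $U^v\subset\mathrm{GL}_2(\mathbb A^{p,v})$, put
$$U_0=K_0U^v,\qquad U_1=K_1U^v,\qquad U_{01}=U_0\cap U_1.$$
Let $Q$ be a finite set of finite places, containing $v$ and the places above $p$, such that $U^v\supset\mathrm{GL}_2(\mathcal O_{F_w})$ for $w\notin Q$. For these $w$, write $T_w,S_w$ for the usual Hecke operators and $\mathrm{Frob}_w$ for a geometric Frobenius. We write $q_w$ for the size of the residue field at any finite place $w$.

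Let $\rho:G_F\to\mathrm{GL}_2(L)$ be continuous, absolutely irreducible and unramified outside $Q$. Define elements of $\mathcal O$ by
$$t_w=\mathrm{tr}\,\rho(\mathrm{Frob}_w),\qquad q_ws_w=\det\rho(\mathrm{Frob}_w).$$
For an $\mathcal O$-module $M$ killed by a power of $p$, let $\mathcal A_\rho^{\rm new}(M)$ be the set of $\phi\in\mathcal A(U_{01},M)$ such that:

- the traces of $\phi$ to levels $U_0$ and $U_1$ vanish;
- $T_w\phi=t_w\phi$ and $S_w\phi=s_w\phi$ for all $w\notin Q$.

**3.1.2 Proposition.** *Suppose that $\rho$ is unramified at $v$, and that $t_w^2\ne(q_w+1)^2s_w$ for some $w\notin Q$. Then there are a nonzero $c\in\mathcal O$, independent of $M$, and maps*
$$\Theta_i:\mathcal A^{\rm new}_\rho(M)\to\mathcal A(U_i,M)\qquad(i=0,1),$$
*which are $J$-equivariant and functorial in $M$, such that $\Theta_0\phi+\Theta_1\phi=c\phi$.*

The proof uses the following lemma and the geometry recalled after it.

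**3.1.3 Lemma** (Boston–Lenstra–Ribet [BLR91]). *The kernel of $\rho:L[G_F]\to M_2(L)$ is the two-sided ideal $\mathfrak J$ generated by the elements*
$$R_\gamma=\gamma^2-\mathrm{tr}\,\rho(\gamma)\,\gamma+\det\rho(\gamma),\qquad\gamma\in G_F.$$

*Proof.* Clearly $\mathfrak J\subset\ker\rho$. Extend $\gamma^*=\det\rho(\gamma)\gamma^{-1}$ to an anti-involution of $L[G_F]$. Modulo $\mathfrak J$ we have $x+x^*\equiv\mathrm{tr}\,\rho(x)$.

For $x\in\ker\rho$ and arbitrary $y,z$, it follows that $xy\equiv y^*x$. Hence $xyz\equiv z^*y^*x\equiv xzy$. So, modulo $\mathfrak J$, the kernel of $\rho$ is annihilated on the right by the ideal generated by commutators. That ideal surjects onto $M_2(L)$, so it contains $1+u$ for some $u\in\ker\rho$. Now $u^2\equiv u^*u\equiv-u^2$, so $u^2\equiv0$. Thus $x\equiv x(1+u)(1-u)\equiv0$. ∎

**3.1.4** Let $B$ be the quaternion algebra obtained from $D$ by changing the invariants at $v$ and at one real place. Identify $B\otimes_F\mathbb A^v$ with $D\otimes_F\mathbb A^v$. Put $K=K_pU^v$, where $K_p\subset J$ is a sufficiently small compact open subgroup. Let $Y_K$ be the Shimura curve of $B$ over $F$, of level $\mathcal O_{B_v}^\times K$. We use two facts about it.

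**Fact (a)** (Congruence relation, [Car86a, §10]). *The module $H^1(Y_{K,\overline F},\mathbb Z_p)$ is unramified at $w\notin Q$, and on it*
$$\mathrm{Frob}_w^2-T_w\mathrm{Frob}_w+q_wS_w=0.$$

With the opposite convention for the Shimura datum, $(T_w,S_w)$ becomes $(T_wS_w^{-1},S_w^{-1})$. One then applies Lemma 3.1.3 to $\rho^\vee(-1)$ below, and nothing else changes.

**Fact (b)** (Čerednik–Drinfeld uniformization, [Če76, Dri76], [Var98, Thm. 5.3]). *Let $\widehat\Omega$ be Drinfeld's formal upper half plane over the integers of the completed maximal unramified extension of $F_v$. Over this ring, $Y_K$ has a model with formal completion*
$$D^\times\backslash\big(\widehat\Omega\times\mathbb Z\times(D\otimes_F\mathbb A^v)^\times/K\big),$$
*where $D^\times$ acts on $\mathbb Z$ through $\mathrm{val}_v\circ\mathrm{Nrd}$. The identification is Hecke equivariant away from $v$. The Frobenius descent datum is the natural one on $\widehat\Omega$, composed with translation by $\pm1$ on $\mathbb Z$.*

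For small $K_p$, the stabilizers in $D^\times$ are central. Indeed, for $\delta$ in a stabilizer, $\delta/\bar\delta$ is a root of unity close to $1$ at $p$, up to conjugation. The model is therefore regular and semistable, with rational components.

The group $\mathrm{GL}_2(F_v)$ has two orbits on the vertices of $\mathcal T\times\mathbb Z$, with stabilizers $K_0$ and $K_1$. It has one orbit on the edges, with stabilizer $K_0\cap K_1$. So the dual graph $\mathcal G$ of the special fibre is bipartite, and its cochain complex with coefficients in $M$ is
$$\mathcal A(U_0,M)^{K_p}\oplus\mathcal A(U_1,M)^{K_p}\longrightarrow\mathcal A(U_{01},M)^{K_p},\qquad(\phi_0,\phi_1)\mapsto\phi_1-\phi_0.$$
Likewise, $H_1(\mathcal G,M)$ is the submodule of $\mathcal A(U_{01},M)^{K_p}$ on which both traces vanish.

Put $H=H^1(Y_{K,\overline F},\mathbb Z_p)\otimes_{\mathbb Z_p}M$. By [SGA7, IX §12 and XV], there is a Hecke equivariant and $G_{F_v}$-equivariant exact sequence
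$$0\to H^1(\mathcal G,M)\to H\to H_1(\mathcal G,M)(-1)\to0.\tag{2}$$
It is obtained by tensoring an exact sequence of free $\mathbb Z_p$-modules with $M$.

Fix an element $\sigma$ of the inertia group at $v$ that maps to a generator of $\mathbb Z_p(1)$, and use it to trivialize the twist. By the Picard–Lefschetz formula, $\sigma-1$ is, up to sign, the composite
$$H\to H_1(\mathcal G,M)\to H^1(\mathcal G,M)\to H.$$
The middle arrow sends a function $\phi$ on the edges to its cohomology class $[\phi]$.

Finally, translation by $\pm2$ on $\mathbb Z$ is induced by a central element of $(D\otimes_F\mathbb A^v)^\times$, since $F^\times$ acts trivially on the quotient in Fact (b). So there is such an element $z$ for which $z^{-1}\mathrm{Frob}_v^2$ acts by $1$ on the left term of (2) and by $q_v^2$ on the right term.

**3.1.5** *Proof of Proposition 3.1.2.* Since $\rho(\sigma)=1$, Lemma 3.1.3 gives a nonzero $c_1\in\mathcal O$ such that $c_1(\sigma-1)$ lies in the two-sided ideal of $\mathcal O[G_F]$ generated by the $R_\gamma$. This constant depends only on $\rho$ and $\sigma$.

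Let $\phi\in\mathcal A_\rho^{\rm new}(M)$, and choose a small $K_p$ fixing it. Let $H[\rho]\subset H$ be the $G_F$-submodule on which $T_w=t_w$ and $S_w=s_w$ for all $w\notin Q$. By Fact (a) and Chebotarev's theorem, every $R_\gamma$ kills $H[\rho]$. Hence $c_1(\sigma-1)$ kills $H[\rho]$.

The operator $z^{-1}\mathrm{Frob}_v^2-1$ kills the left term of (2). It therefore induces a Hecke equivariant map $H_1(\mathcal G,M)\to H$. The image of $\phi$ under this map lies in $H[\rho]$ and lifts $(q_v^2-1)\phi$. Applying $c_1(\sigma-1)$, we obtain
$$c_2[\phi]=0,\qquad c_2=c_1(q_v^2-1)\neq0.$$
Thus $c_2\phi=\phi_0+\phi_1$ for some $\phi_i\in\mathcal A(U_i,M)$.

Two choices of $\phi_i$ differ by a function invariant under both $K_0$ and $K_1$, hence under $\mathrm{SL}_2(F_v)$. By strong approximation, such a function factors through the reduced norm. It is therefore killed by $T_w^2-(q_w+1)^2S_w$. With $w$ as in the statement, put
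$$\Theta_i\phi=\big(T_w^2-(q_w+1)^2S_w\big)\phi_i.$$
This does not depend on the decomposition of $c_2\phi$. It follows that $\Theta_i$ commutes with $J$ and with all $\mathcal O$-linear maps $M\to M'$. The proposition holds with $c=c_2\big(t_w^2-(q_w+1)^2s_w\big)$. ∎

### 3.2 The proof of Theorem A

**3.2.1 Theorem.** *Let $F$ be any totally real field, $\pi$ a Hilbert representation over $F$, and $v\nmid p$ a finite place. Then (1) holds.*

*Proof.* By the results recalled in the introduction, we may assume that $\pi_v$ is special, and (1) holds after semisimplification. A two-dimensional Frobenius-semisimple Weil–Deligne representation with nonzero monodromy is determined by its semisimplification. So it suffices to show that the monodromy is nonzero.

*Step 1: reductions.* After twisting by a Hecke character of finite order, we may assume that $\pi_v$ is an unramified twist of the Steinberg representation.

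Choose a totally real quadratic extension $F'/F$ in which $v$ splits and every $\mathfrak p\mid p$ is inert. The base change of $\pi$ to $F'$ is special above $v$. It is therefore cuspidal, and it is a Hilbert representation with Galois representation $\rho_\pi|_{G_{F'}}$. So we may assume (H).

Suppose now that the monodromy vanishes. Then $\rho=\rho_\pi$ is unramified at $v$. We derive a contradiction.

*Step 2: an eigenform.* Take $L$ large enough that $\rho$ is defined over it. The Hecke eigenvalues of $\pi$ are algebraic. We choose $L\subset\mathbb C$ to agree on algebraic numbers with the fixed isomorphism $\overline{\mathbb Q}_p\simeq\mathbb C$.

Choose $\mathcal E$ and $U^v$ so that $U_0$ and $U_1$ are small and $\pi$ occurs in $\mathcal M(U_{01})\otimes\mathbb C$. With $Q$ as in 3.1.1, the numbers $t_w,s_w$ are the Hecke eigenvalues of $\pi$. There is thus a nonzero $f\in\mathcal M(U_{01})$ with these eigenvalues.

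By strong multiplicity one, all components of $f$ in the decomposition of 2.1.4 are cusp forms belonging to $\pi$. Since $\pi_v$ has no spherical vector, the traces of $f$ to $U_0$ and $U_1$ vanish. Also $t_w^2\ne(q_w+1)^2s_w$ for $w\notin Q$, because $\pi_w$ is infinite-dimensional.

Choose a component $X_{01}$ of $X_{U_{01}}$ on which $f\ne0$. Let $\mathrm{pr}_i:X_{01}\to X_i$ be the maps to the corresponding components of $X_{U_i}$. The three levels have the same determinant, so $X_{01}$ is the whole inverse image of $X_i$.

*Step 3: $f$ is a sum of formal oldforms.* By Lemma 2.5.3, $f_y\in\mathcal A^{\rm new}_\rho(M_y)$ for every framed object $y$. The maps $\Theta_i$ of Proposition 3.1.2 are functorial and $J$-equivariant, so $y\mapsto\Theta_if_y$ is a rule of level $U_i$. Lemma 2.5.4 gives $u_i\in\widehat\Gamma(X_i,\mathcal E)$ with
$$cf=\mathrm{pr}_0^*u_0+\mathrm{pr}_1^*u_1.\tag{3}$$

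*Step 4: $f$ is a sum of meromorphic oldforms.* Let $\mathcal B_i\subset\mathcal R(X_i)$ be the $\mathcal K(X_i)$-algebra generated by the coordinates of $u_i$. It is finite-dimensional by Theorem 2.4.4.

By Remark 2.4.5, $\mathcal B_i\otimes_{\mathcal K(X_i)}\mathcal K(X_{01})$ is the $\mathcal K(X_{01})$-subalgebra of $\mathcal R(X_{01})$ generated by the coordinates of $\mathrm{pr}_i^*u_i$. The coordinates of $f$ lie in $\mathcal K(X_{01})$. So, by (3), this subalgebra is the same for $i=0$ and $i=1$. Call it $\mathcal B$, and let $n\geq1$ be its dimension.

Apply the trace of $\mathcal B/\mathcal K(X_{01})$ to the coordinates in (3). Traces commute with extension of scalars, so
$$nc\,f=\mathrm{pr}_0^*g_0+\mathrm{pr}_1^*g_1,\tag{4}$$
where $g_i=\mathrm{Tr}_{\mathcal B_i/\mathcal K(X_i)}(u_i)$ is a rational section of $\mathcal E$ on $X_i$. These function fields have characteristic zero, so $nc\ne0$.

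*Step 5: the $g_i$ are holomorphic.* Write $X_\bullet(\mathbb C)=\Gamma_\bullet\backslash\mathfrak H^\Sigma$, where $\Gamma_\bullet=\mathrm{SL}_2(\mathcal O_{F,(p)})\cap\gamma U_\bullet\gamma^{-1}$ for a fixed $\gamma\in\mathrm{GL}_2(\mathbb A^p)$. By (4), the pullbacks of $g_0$ and $g_1$ to $\mathfrak H^\Sigma$ have the same polar set. This is a proper closed subset, stable under $\Gamma_0$ and $\Gamma_1$.

By strong approximation, the group
$$\Gamma=\mathrm{SL}_2(\mathcal O_{F,(p)})\cap\gamma\big(\mathrm{GL}_2(F_v)U^v\big)\gamma^{-1}$$
is dense in $\mathrm{SL}_2(F_v)$, and also dense in $\mathrm{SL}_2(\mathbb R)^\Sigma$. The first density implies that $\Gamma$ is generated by $\Gamma_0$ and $\Gamma_1$ [Ser80, II.1.4]. The second implies that every $\Gamma$-orbit in $\mathfrak H^\Sigma$ is dense. So the polar set is empty. By Koecher's principle, $g_0$ and $g_1$ are Hilbert modular forms with values in $\mathcal E$.

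*Step 6: conclusion.* Give $\mathcal E$ the hermitian metric defined by the Hodge metric and by the sum of squared absolute values over $A[p^N]$. It is compatible with both maps $\mathrm{pr}_i$. Since $f$ is cuspidal, the Petersson products below converge, and (4) gives
$$nc\,\langle f,f\rangle_{X_{01}}=\langle g_0,\mathrm{pr}_{0*}f\rangle_{X_0}+\langle g_1,\mathrm{pr}_{1*}f\rangle_{X_1}=0.$$
This contradicts $f|_{X_{01}}\neq0$. ∎
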